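\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Linearization of Monge--Amp\`ere Equations\\ without Regularity of the Target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Differentiating a transport map with respect to its target is a basic step in statistical optimal transport. Existing theorems require the target to be finitely supported, or regular enough for the linearized equation to be uniformly elliptic. We remove this requirement. Let the reference density be continuous and positive on a convex body, and let $\{P_t\}_{t\in I}$ arise from an \emph{arbitrary} probability measure with finite first moment by a Lipschitz flow and a continuous reweighting, subject to mild conditions at infinity. We prove that the Brenier potentials form a $\CC^1$ curve in $L^1$, and in every $L^r$ with $r<\infty$ if the supports are bounded. The derivative is the unique finite-energy solution of a linearized Monge--Amp\`ere equation whose coefficient is the Hessian measure of the potential. The maps are differentiable as measures, and in stronger senses when the targets have densities. The proof shows that the inverse of the linearized operator is continuous under locally uniform convergence of convex functions. We apply the result to quantile regression and to central limit theorems for nonconvex and singular targets.
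\end{abstract}

\section{Introduction}
Limit laws and influence functions in optimal transport are derived from the first-order response of the transport map to a change in its target \cite{MBNW,GSWA,Kono}. Let $Q$ be a reference measure with density $q$ on $\Omega\subset\R^d$, let $\{P_t\}_{t\in I}$ be a curve of probability measures, and let $\phi_t$ be a convex function whose gradient pushes $Q$ forward to $P_t$. If $P_t$ has a density $p_t$ on a set $\Omega_t$, this is a weak form of
\[
p_t(\nabla\phi_t)\det(D^2\phi_t)=q\quad\text{in }\Omega,\qquad \nabla\phi_t(\Omega)=\Omega_t .
\]
We ask when $t\mapsto\phi_t$ is a $\CC^1$ curve, and which equation determines its derivative.

For smooth data on fixed domains the question goes back to Loeper \cite{Loeper}; see \cite{MBNW} for the torus. Gonz\'alez-Sanz and Sheng \cite[Theorem~3.2]{GS} allowed the supports to move. They take $\Omega$ uniformly convex and $\CC^2$, $\log q\in\CC^{0,\alpha}$, and $\Omega_t=\{h_t<0\}$ with $h_t$ uniformly convex. They also require $h_t$ and $\log p_t$ to be $\CC^1$ curves in $\CC^{2,\gamma}$ and $\CC^{1,\gamma}$, where $\gamma>\alpha$. Then $\nabla\phi_t$ is a $\CC^1$ curve in $\CC^{1,\alpha}(\overline\Omega)$, and $\xi=\partial_t\phi_t$ solves
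\begin{equation}\label{eq:classical}
\begin{aligned}
\tr([D^2\phi_t]^{-1}D^2\xi)+\nabla\log p_t(\nabla\phi_t)\cdot\nabla\xi&=-(\partial_t\log p_t)(\nabla\phi_t)&&\text{in }\Omega,\\
\nabla h_t(\nabla\phi_t)\cdot\nabla\xi&=-(\partial_th_t)(\nabla\phi_t)&&\text{on }\partial\Omega.
\end{aligned}
\end{equation}
Caja-Lopez, Delgadino and Kitagawa \cite{CDK} put this equation in divergence form and obtained higher time derivatives. They also proved differentiability for H\"older densities on fixed, smooth, uniformly convex domains. The inference results of \cite{GSWA,Kono} likewise assume regular densities on smooth convex supports. In all these works $D^2\phi_t$ is bounded and uniformly positive. At the opposite extreme, finitely supported targets can be treated by finite-dimensional calculus \cite{KMT,GKL,BGL}.

Stability theory needs no regularity of the target. Potentials are Lipschitz with respect to the square root of the $\chi^2$ divergence \cite{DM} and, for log-concave references on convex bodies, with respect to $W_2$ \cite{OpenAI,LM}. Such bounds give differentiability at almost every time along a Lipschitz curve. They do not give it at a prescribed target, and they do not show that the derivative is continuous or characterize it.

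To our knowledge, no general differentiability theorem was available between these two extremes. This gap contains nonconvex or disconnected supports, discontinuous densities, and measures on lower-dimensional sets.

\subsubsection*{Results and Methodology}
Theorem~\ref{thm:main} establishes $\CC^1$ dependence along solutions of
\begin{equation}\label{eq:continuity}
\partial_tP_t+\diver(v_tP_t)=f_tP_t
\end{equation}
with no regularity assumption on $P_0$. The derivative is characterized by a weak form of
\[
D\xi=v_t(\nabla\phi_t)\,dx+D^2\phi_t\,z,\qquad -\diver(qz)=q\,f_t(\nabla\phi_t),\qquad z\cdot\nu=0\ \text{ on }\partial\Omega,
\]
where $\nu$ is the outer normal and $D^2\phi_t$ is a matrix-valued measure that may be singular or degenerate. Theorem~\ref{thm:maps} then treats the maps when the targets have densities. In particular, the $\CC^{1,\alpha}$ differentiability of \cite{GS} persists near almost every point without convexity of the target.

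The implicit function theorem is not available in this generality. We smooth the data and pass to the limit in the linearized equation. Smoothing is also used in \cite{CDK,LM}, where uniform bounds suffice. We need convergence of the solutions, although the Hessians converge only weakly, and for general elliptic operators weak convergence of the coefficients does not identify the limit equation.

The main step, Proposition~\ref{prop:resolvent}, shows that for Hessians it does; this is a form of Mosco convergence \cite{Mosco}. Concavity of $\log\det$ makes a difference of two dual potentials a subsolution of the linearized equation. Conservation of mass forces the defect to be of second order, with a constant independent of ellipticity. The linear problem is therefore a \emph{uniform} limit of transport problems, and it inherits their stability. The concavity argument is that of McCann \cite{McCann97}, along the generalized geodesics of \cite{AGS}.

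\subsubsection*{Organization}
Section~\ref{sec:notation} fixes notation, Section~\ref{sec:main} states the theorems, and Section~\ref{sec:appl} gives statistical consequences. The two theorems are proved in Sections~\ref{sec:proof} and~\ref{sec:maps}.

\section{Notation}\label{sec:notation}
A \emph{domain} is a nonempty, bounded, connected, open subset of $\R^d$. Unspecified integrals are taken with respect to Lebesgue measure, and $\bar\zeta$ is the Lebesgue mean of $\zeta$ over its domain. Vague convergence of measures means convergence against $\CC_c$. We write $r_0=2d/(2d-1)$ for the exponent conjugate to $2d$.

Throughout, $\Omega$ is a convex domain and $Q=q\,dx$ is a probability measure on it with
\[
q\in\CC(\overline\Omega),\qquad \min_{\overline\Omega}q>0 .
\]
If $P$ has a finite first moment, $\phi_P$ denotes the unique convex function on $\Omega$ with $(\nabla\phi_P)_\#Q=P$ and $\int\phi_P\,dQ=0$ \cite{Brenier,McCann95}. We abbreviate $\phi_t=\phi_{P_t}$.

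Let $\phi$ be convex on a convex domain $U$. Its conjugate is $\phi^*(y)=\sup_{x\in U}(x\cdot y-\phi(x))$. Its distributional Hessian $D^2\phi$ is a Radon measure with values in the positive semidefinite matrices, and $\Delta\phi$ is the trace of this measure. A vector-valued distribution $\sigma$ has \emph{finite energy} if $\sigma=D^2\phi\,z$ for a Borel field $z$ with $\int z\cdot d(D^2\phi)z<\infty$. For two such distributions and a positive weight $q\in\CC(\overline U)$, set
\[
\langle\sigma,\sigma'\rangle_{\phi,q}=\int_Uq\;z\cdot d(D^2\phi)\,z',\qquad\|\sigma\|_{\phi,q}^2=\langle\sigma,\sigma\rangle_{\phi,q}.
\]
These quantities do not depend on the choice of $z,z'$, and different weights give equivalent norms. We put $\|\sigma\|_{\phi,q}=\infty$ for all other $\sigma$, and we omit $q$ when $q=1$. The \emph{energy space} is
\[
\CH_\phi=\{\zeta\in L^1(U):\|D\zeta\|_\phi<\infty\}.
\]
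If $\phi\in\CC^2(\overline U)$ and $D^2\phi>0$ on $\overline U$, then $\CH_\phi=H^1(U)$ and $\langle\sigma,\sigma'\rangle_{\phi,q}=\int q\,\sigma\cdot[D^2\phi]^{-1}\sigma'$.

\section{Main Result}\label{sec:main}
Let $I$ be an open interval containing $0$. The following definition restricts how the target moves and places no regularity condition on the target itself.

\begin{definition}\label{def:adm}
A curve $\{P_t\}_{t\in I}$ of probability measures on $\R^d$ is \emph{admissible} if there are continuous functions $v:I\times\R^d\to\R^d$ and $f:I\times\R^d\to\R$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For each compact $J\subset I$ there are $L<\infty$ and $\beta>2d$ such that, for all $t\in J$, the field $v_t$ is Lipschitz and
\begin{gather}
|v_t(y)|+(1+|y|)\,|Dv_t(y)|\le L\quad\text{for a.e. }y,\label{eq:V}\\
\int(|y|+|f_t|^\beta)\,dP_t\le L.\label{eq:F}
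\end{gather}
\item $P_t=(X_t)_\#(e^{F_t}P_0)$, where $\partial_tX_t=v_t(X_t)$, $X_0=\mathrm{id}$, and $F_t=\int_0^tf_s(X_s)\,ds$.
\end{enumerate}
\end{definition}

By Scheff\'e's lemma, $t\mapsto e^{F_t}$ is continuous in $L^1(P_0)$, so $P_t$ is weakly continuous. Fubini's theorem and \eqref{eq:F} give \eqref{eq:continuity} and $\int f_t\,dP_t=0$. If the supports stay bounded, \eqref{eq:F} is automatic, and \eqref{eq:V} is obtained by cutting off any field that is locally Lipschitz in $y$, locally uniformly in $t$.

\begin{theorem}\label{thm:main}
Let $\{P_t\}_{t\in I}$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item The curve $t\mapsto\phi_t$ is $\CC^1$ in $L^1(\Omega)$. If $P_0$ has bounded support, it is $\CC^1$ in $L^r(\Omega)$ for every $r<\infty$.
\item For every $t\in I$, the derivative $\xi_t=\partial_t\phi_t$ is the unique element of $L^1(\Omega)$ such that $\int\xi_t\,dQ=0$, the distribution $\sigma_t=D\xi_t-v_t(\nabla\phi_t)\,dx$ has finite energy, and
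\begin{equation}\label{eq:lin}
\langle\sigma_t,D\zeta\rangle_{\phi_t,q}=\int_\Omega f_t(\nabla\phi_t)\,\zeta\,dQ\qquad\text{for all }\zeta\in\CH_{\phi_t}.
\end{equation}
\item For every $b\in\CC_c(\Omega;\R^d)$, the function $t\mapsto\int b\cdot\nabla\phi_t$ is $\CC^1$, with derivative $\int b\cdot dD\xi_t$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\roman*)]
\item Under the assumptions of \cite{GS}, equation \eqref{eq:lin} is the weak form of \eqref{eq:classical}. If the target has finitely many atoms $y_i$, then $\CH_\phi$ consists of the functions that are constant on each Laguerre cell. Their energy is $\sum_{i<j}(\zeta_i-\zeta_j)^2|y_i-y_j|^{-1}\int_{\Gamma_{ij}}q$, where $\Gamma_{ij}$ is the interface between two cells. This is the graph Laplacian of \cite{KMT}.
\item One cannot take $r=\infty$, and the maps need not be differentiable in $L^1$. For $Q$ uniform on $(0,1)$ and $P_t=(\frac12+t)\delta_0+(\frac12-t)\delta_1$, we have $\phi_t(x)=(x-\frac12-t)_++c(t)$. Thus $\xi_t$ has a jump.
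\item Neither the continuity of $q$ nor the convexity of $\Omega$ can be dropped. If $q$ jumps at its median in the preceding example, the one-sided derivatives at $t=0$ differ. The same happens for $Q$ uniform on $(0,2)^2\setminus[1,2)^2$ and $P_t=(\frac23+t)\delta_0+(\frac13-t)\delta_{e_2}$. There, up to a constant, $\phi_t=(x_2-1-\frac32t)_+$ for $t\le0$ and $\phi_t=(x_2-1-3t)_+$ for $t\ge0$.
\item We do not strengthen the up-to-the-boundary H\"older conclusion of \cite{GS} in its own setting. We use that conclusion, for $\CC^\infty$ data, in the proof.
\end{enumerate}
\end{remark}

The curves of \cite{GS} are admissible, and they remain so when convexity of the target is removed.

\begin{lemma}
Let $\Omega'$ be a domain, and let $\{h_t\}$ and $\{\log p_t\}$ be $\CC^1$ curves in $\CC^2(\overline{\Omega'})$ and $\CC^1(\overline{\Omega'})$, respectively. Assume that the sets $\{h_t\le0\}$ lie in one compact subset of $\Omega'$, and that $|\nabla h_t|=1$ on $\{h_t=0\}$. If the measures $P_t=p_t\mathbf 1_{\{h_t<0\}}dy$ have mass one, they form an admissible curve.
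\end{lemma}
\begin{proof}
Let $\chi\in\CC_c^\infty(\Omega')$ equal $1$ on that compact set, and put
\[
v_t=-\chi\,\partial_th_t\,\nabla h_t,\qquad f_t=\chi\,(\partial_t\log p_t+v_t\cdot\nabla\log p_t+\diver v_t).
\]
The field $(1,v)$ is tangent to the hypersurface $\{h=0\}$ of space-time, so $X_t$ maps $\{h_0<0\}$ onto $\{h_t<0\}$. On $\{h_0<0\}$, Liouville's formula gives $\partial_t\log(p_t(X_t)\det DX_t)=f_t(X_t)$. This is condition (2).
\end{proof}

When the targets have densities, the maps are differentiable in stronger senses. We write $\nabla\xi_t$ for the density of the absolutely continuous part of $D\xi_t$.

\begin{theorem}\label{thm:maps}
Let $\{P_t\}_{t\in I}$ be admissible, with $P_0$ absolutely continuous, and let $t_0\in I$.
\begin{enumerate}[label=(\alph*)]
\item If $v=0$, then $(\nabla\phi_t-\nabla\phi_{t_0})/(t-t_0)\to\nabla\xi_{t_0}$ in measure as $t\to t_0$.
\item Let $P_0$ be concentrated on a domain $\Omega_0$ on which its density is bounded away from $0$ and $\infty$. Assume that each $X_t(\Omega_0)$ is convex and that $Dv$ is continuous in $(t,y)$. Then, for some $s>1$, the curve $t\mapsto\nabla\phi_t$ is $\CC^1$ in $L^s(\Omega)$ near $t_0$.
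\item Let $0<\alpha<\gamma\le1$ and $q\in\CC^{0,\alpha}_{\rm loc}(\Omega)$, and let $V$ be an open set with $P_{t_0}(V)=1$. Assume that, for every closed ball $B\subset V$, the log-densities $\log p_t$ form a $\CC^1$ curve in $\CC^{1,\gamma}(B)$ near $t_0$. Then almost every $x_0\in\Omega$ is the center of a closed ball $B_0$ such that $t\mapsto\nabla\phi_t$ is $\CC^1$ in $\CC^{1,\alpha}(B_0)$ near $t_0$, and $\xi_t$ solves the first line of \eqref{eq:classical} in $B_0$. If $V$ is a convex domain on which $\log p_{t_0}$ is bounded, this holds for every $x_0\in\Omega$.
\end{enumerate}
\end{theorem}

\section{Applications}\label{sec:appl}
\subsection{Transport-based Quantile Regression}
Let $P_a$ be the conditional law of a response in $\R^d$ given a covariate value $a$ in an open set $O\subset\R^m$. The conditional quantile function is $\nabla\phi_{P_a}$ \cite{CCG}. Its regularity in $a$ was obtained in \cite{GS} for uniformly convex conditional supports.

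\begin{corollary}
The map $a\mapsto\phi_{P_a}\in L^1(\Omega)$ is $\CC^1$ in each of the following models.
\begin{enumerate}[label=(\arabic*)]
\item $P_a$ is the law of $\mu(a)+\Sigma(a)Z$, where $\mu$ and $\Sigma$ are $\CC^1$, $\Sigma(a)$ is invertible, and $Z$ is any bounded random vector.
\item $P_a=p(\cdot,a)\,\pi$ for a Borel measure $\pi$ and a function $p>0$. The score $\nabla_a\log p$ is continuous on $\R^d\times O$, and $\int(|y|+|\nabla_a\log p|^\beta)\,dP_a$ is locally bounded for some $\beta>2d$.
\end{enumerate}
In model (2), if $\pi$ is absolutely continuous, $a\mapsto\nabla\phi_{P_a}$ has partial derivatives in measure.
\end{corollary}
\begin{proof}
Short segments in the direction $a_j$ give admissible curves. In (1), take $f=0$ and cut off the field $v=\partial_j\mu+\partial_j\Sigma\,\Sigma^{-1}(y-\mu)$. In (2), take $v=0$ and $f=\partial_j\log p$. Theorems~\ref{thm:main} and~\ref{thm:maps}(a) provide the partial derivatives. Those of the potential are continuous in $a$ by Corollary~\ref{cor:cont} below.
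\end{proof}

\subsection{Hadamard Differentiability and a Central Limit Theorem}
Known Lipschitz estimates extend Theorem~\ref{thm:main} to all square-integrable directions. We use two of them. For $P'\ll P$ supported in a fixed ball, \cite[Corollary~3.2]{DM} gives
\begin{equation}\label{eq:DM}
\|\phi_{P'}-\phi_P\|_{L^2(Q)}^2\le C\int(dP'/dP-1)^2\,dP .
\end{equation}
If $q$ is log-concave, \cite[Theorem~1.4]{LM} gives
\begin{equation}\label{eq:LM}
\|\phi_{P'}-\phi_P\|_{L^2(Q)}\le C\,W_2(P,P')
\end{equation}
for compactly supported $P,P'$, with $C$ depending only on $\Omega$. By Lemma~\ref{lem:stab} and Fatou's lemma, \eqref{eq:LM} extends to all measures with finite second moments. Below, $L^2_0(P)$ is the mean-zero subspace of $L^2(P)$.

\begin{corollary}\label{cor:had}
Let $t_n\downarrow0$.
\begin{enumerate}[label=(\arabic*)]
\item For every $P$ with bounded support there is a bounded linear map $\mathcal G_P:L^2_0(P)\to L^2(Q)$ such that
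\[
t_n^{-1}(\phi_{(1+t_nf_n)P}-\phi_P)\to\mathcal G_Pf\quad\text{in }L^2(Q)
\]
whenever $f_n\to f$ in $L^2_0(P)$ and $1+t_nf_n\ge0$.
\item Let $q$ be log-concave. For every $P$ with finite second moment there is a bounded linear map $\mathcal D_P:L^2(P;\R^d)\to L^2(Q)$ such that
\[
t_n^{-1}(\phi_{P_n}-\phi_P)\to\mathcal D_Pv\quad\text{in }L^1(Q)
\]
whenever $v\in L^2(P;\R^d)$ and $W_2(P_n,(\mathrm{id}+t_nv)_\#P)=o(t_n)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) For bounded continuous $b\in L^2_0(P)$, the curve $(1+tb)P$ is admissible near $0$. Let $\mathcal G_Pb$ be its derivative $\xi_0$. This is linear in $b$ by \eqref{eq:lin} and bounded by \eqref{eq:DM}, so it extends to $L^2_0(P)$. By \eqref{eq:DM} again,
\[
\limsup_n t_n^{-1}\|\phi_{(1+t_nf_n)P}-\phi_{(1+t_nb)P}\|_{L^2(Q)}\le C\|f-b\|_{L^2(P)}.
\]
Let $b\to f$.

(2) Argue in the same way with \eqref{eq:LM} and the flow $X_t$ of a field $b\in\CC_c^\infty$. Here $W_2(P_n,(X_{t_n})_\#P)\le t_n\|v-b\|_{L^2(P)}+o(t_n)$.
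\end{proof}

Now let $Z_1,Z_2,\dots$ be i.i.d. Let $K\geq 0$ be a measurable kernel such that each $K(\cdot,z)$ is a probability density with respect to a $\sigma$-finite measure $\pi$ of bounded support. Set
\[
p_K=\mathbb E K(\cdot,Z_1),\qquad P_K=p_K\pi,\qquad \widehat P_n=\frac1n\sum_{i=1}^nK(\cdot,Z_i)\,\pi .
\]
The next result concerns potentials. Unlike the limit theorem for maps in \cite[Section~4.2]{GS}, it needs neither smoothness nor positivity of $K$, and no condition on the shape of the support.

\begin{proposition}
Assume $\mathbb E\int_{\{p_K>0\}} K(y,Z_1)^2/p_K(y)\,d\pi(y)<\infty$. Then $\sqrt n(\phi_{\widehat P_n}-\phi_{P_K})$ converges in distribution in $L^2(Q)$ to $\mathcal G_{P_K}\mathbb G$, where $\mathbb G$ is the centered Gaussian element of $L^2_0(P_K)$ with the covariance of $K(\cdot,Z_1)/p_K$.
\end{proposition}
\begin{proof}
Almost surely $\widehat P_n\ll P_K$. The central limit theorem in Hilbert space gives $\sqrt n(d\widehat P_n/dP_K-1)\to\mathbb G$ in distribution. Apply Corollary~\ref{cor:had}(1) and the delta method \cite[Theorem~3.10.4]{VW}.
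\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
A \emph{pair} $(U,\phi)$ consists of a convex domain and a convex function on it with $\nabla\phi\in L^1(U)$. The pair is \emph{smooth} if $\phi\in\CC^2(\overline U)$ and $D^2\phi>0$ on $\overline U$. Convex domains $U_n\subset U$ \emph{exhaust} $U$ if every compact subset of $U$ lies in $U_n$ for large $n$. We write $(U_n,\phi_n)\to(U,\phi)$ if, in addition,
\[
\phi_n\to\phi\ \text{ locally uniformly},\qquad \sup_n\|\nabla\phi_n\|_{L^1(U_n)}<\infty .
\]
In that case $\nabla\phi_n\to\nabla\phi$ a.e.\ with locally uniform bounds, and $D^2\phi_n\to D^2\phi$ vaguely.

Functions on $U_n$ are extended by zero. For weights, $q_n\to q$ means $\sup_{U_n}|q_n-q|\to0$. The trace and Sobolev constants of a convex domain are controlled by its diameter and inradius, so they are uniform along such sequences.

Let $\rho_\eps$ be a standard mollifier. Every pair is the limit of the smooth pairs
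\[
U^\eps=\{x\in U:\dist(x,\partial U)>2\eps\},\qquad\phi^\eps=\phi*\rho_\eps+\eps|x|^2 .
\]

\subsection{The Energy Space}
The Riesz representation theorem in $L^2(q\,D^2\phi)$, where $\CC_c$ is dense, gives
\begin{equation}\label{eq:dual}
\|\sigma\|_{\phi,q}^2=\sup_{b\in\CC_c^\infty(U;\R^d)}\Big\{2\int q\,b\cdot d\sigma-\int q\,b\cdot d(D^2\phi)\,b\Big\}
\end{equation}
for every vector Radon measure $\sigma$. Since $|Az|^2\le(\tr A)\,z\cdot Az$ for $A\ge0$, we also have, for Borel $g\ge0$,
\begin{equation}\label{eq:CS}
\int g\,d|\sigma|\le\Big(\int g^2\,d\Delta\phi\Big)^{1/2}\|\sigma\|_\phi .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $(U,\phi)$ be a pair and $\zeta\in\CH_\phi$.
\begin{enumerate}[label=(\arabic*)]
\item $\|\zeta-\bar\zeta\|_{L^{r_0}(U)}\le C\|\nabla\phi\|_{L^1}^{1/2}\|D\zeta\|_\phi$, where $C$ depends only on $d$ and on the diameter and inradius of $U$.
\item $\|D(\zeta*\rho_\eps)\|_{\phi^\eps}\le\|D\zeta\|_\phi$, the left side being computed on $U^\eps$.
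\end{enumerate}
Suppose further that $(U_n,\phi_n)\to(U,\phi)$, that $q_n\to q$, and that $\sigma_n\to\sigma$ in distributions with $\|\sigma_n\|_{\phi_n}$ bounded.
\begin{enumerate}[label=(\arabic*),start=3]
\item $\sigma_n\to\sigma$ vaguely, and $\|\sigma\|_{\phi,q}\le\liminf\|\sigma_n\|_{\phi_n,q_n}$.
\item If $\tau_n\to\tau$ in distributions and $\|\tau_n\|_{\phi_n}\to\|\tau\|_\phi<\infty$, then $\langle\sigma_n,\tau_n\rangle_{\phi_n,q_n}\to\langle\sigma,\tau\rangle_{\phi,q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We follow the argument for improved Poincar\'e inequalities in \cite{DD}. Let $\delta=\dist(\cdot,\partial U)$, and let $B$ be the ball concentric with a largest inscribed ball and of half its radius. For smooth $\zeta$, integrate $\nabla\zeta$ along the segments from $x$ to $B$. Concavity of $\delta$ gives $|x-y|\le C\delta(y)$ for $y$ on these segments. Hence
\[
\Big|\zeta(x)-\frac1{|B|}\int_B\zeta\Big|\le C\int_{\{y\in U:\,|x-y|\le C\delta(y)\}}\frac{|\nabla\zeta(y)|}{|x-y|^{d-1}}\,dy .
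\]
Since $1-d+d/r_0=\frac12$, Minkowski's inequality yields
\begin{equation}\label{eq:poinc}
\|\zeta-\bar\zeta\|_{L^{r_0}}\le C\int\delta^{1/2}\,d|D\zeta| .
\end{equation}
Mollification extends this to $\zeta\in L^1\cap BV_{\rm loc}$. Testing $\Delta\phi$ with $(\delta-\eps)_+$ shows that $\int\delta\,d\Delta\phi\le\|\nabla\phi\|_{L^1}$. Now apply \eqref{eq:CS}.

(2) Let $b\in\CC_c^\infty(U^\eps;\R^d)$. Since $D^2\phi^\eps\ge\rho_\eps*D^2\phi$, the expression in \eqref{eq:dual} for $(\phi^\eps,D\zeta*\rho_\eps,b)$ is at most an average of the expressions for $(\phi,D\zeta)$ at translates of $b$.

(3) By \eqref{eq:CS}, the $\sigma_n$ have locally bounded mass, which gives vague convergence. The inequality then follows from \eqref{eq:dual}.

(4) Take $c>\sup q$. We have $c\|\tau_n\|^2_{\phi_n}=\|\tau_n\|^2_{\phi_n,q_n}+\|\tau_n\|^2_{\phi_n,c-q_n}$. The left side converges, and (3) applies to both terms on the right. Hence $\|\tau_n\|_{\phi_n,q_n}\to\|\tau\|_{\phi,q}$. Applying (3) to $\tau_n+\lambda\sigma_n$ now gives
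\[
\liminf_n 2\lambda\langle\sigma_n,\tau_n\rangle_{\phi_n,q_n}\ge2\lambda\langle\sigma,\tau\rangle_{\phi,q}-C\lambda^2\qquad(\lambda\in\R).
\]
Divide by $|\lambda|$ and let $\lambda\to0$ from both sides.
\end{proof}

By (1) and (3), $\CH_\phi/\R$ is a Hilbert space. We will also use the following \emph{compactness property}. If $(U_n,\phi_n)\to(U,\phi)$ and $\zeta_n\in\CH_{\phi_n}$ have mean zero and bounded energy, then they are bounded in $L^{r_0}$ and in $BV_{\rm loc}$. A subsequence therefore converges in $L^1(U)$, and weakly in $L^{r_0}(U)$, to an element of $\CH_\phi$.

We record the standard stability properties of transport in the form needed here.

\begin{lemma}\label{lem:stab}
\begin{enumerate}[label=(\arabic*)]
\item If $(U_n,\phi_n)\to(U,\phi)$, then $\phi_n^*\to\phi^*$ locally uniformly on $\R^d$.
\item Let $U_n$ exhaust $U$, let $q_n\to q$, and let $\mu_n\to\mu$ weakly with bounded first moments. Let $\phi_n,\phi$ be convex, with $(\nabla\phi_n)_\#(q_ndx)=\mu_n$, $(\nabla\phi)_\#(q\,dx)=\mu$ and $\int\phi_nq_n=\int\phi q=0$. Then $(U_n,\phi_n)\to(U,\phi)$, and $\phi_n\to\phi$ in $L^1(U)$.
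\end{enumerate}
\end{lemma}
\begin{proof}
(1) The conjugates are uniformly Lipschitz, and clearly $\liminf\phi_n^*\ge\phi^*$. We may assume $0\in U$. For $0<\lambda<1$, convexity gives
\[
\lambda\phi_n^*(y)\le\sup_{x\in\lambda U}(x\cdot y-\phi_n(x))+(1-\lambda)\phi_n(0).
\]
Since $\lambda U\Subset U$, we can let $n\to\infty$ and then $\lambda\to1$.

(2) The gradients are bounded in $L^1$, so the $\phi_n$ are bounded in $L^{r_0}$ by \eqref{eq:poinc}. Being convex, they are precompact for locally uniform convergence, and hence in $L^1$. Any limit has the properties that characterize $\phi$.
\end{proof}

\subsection{Estimates Independent of Ellipticity}
For functions vanishing on the boundary, and under bounds on $\det D^2\phi$, a Sobolev inequality for this energy is due to Tian and Wang \cite{TW}. The need for a version without boundary conditions is raised in \cite{CDK}. A smaller exponent suffices for us, and it requires no bound on the determinant. Put $\kappa=1+1/d$.

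\begin{lemma}\label{lem:sob}
Let $(K,\phi)$ be a smooth pair with $|\nabla\phi|\le R$. Then, for all $\zeta\in H^1(K)$,
\[
\int_K\zeta^2\Delta\phi+\|\zeta\|_{L^{2\kappa}}^2\le C\big(\|D\zeta\|_\phi^2+\|\zeta\|_{L^1}^2\big),
\]
where $C$ depends only on $d$, $R$, and the diameter and inradius of $K$.
\end{lemma}
\begin{proof}
Let $H=\int\zeta^2\Delta\phi$. Integration by parts and the trace inequality give $H\le CR\|\zeta^2\|_{W^{1,1}}$. By \eqref{eq:CS}, $\|\nabla(\zeta^2)\|_{L^1}\le2H^{1/2}\|D\zeta\|_\phi$. Together these yield
\[
H+\|\zeta^2\|_{W^{1,1}}\le C(\|D\zeta\|_\phi^2+\|\zeta\|_{L^2}^2).
\]
Use the embedding $W^{1,1}\subset L^\kappa$, and absorb the last term by means of $\|\zeta\|_{L^2}^2\le\eps\|\zeta\|_{L^{2\kappa}}^2+C_\eps\|\zeta\|_{L^1}^2$.
\end{proof}

Let $(U,\phi)$ be a pair, and let $k\in\CC_c(U)$ with $\int k=0$. Denote by $G_\phi k$ the element of $\CH_\phi$ with mean zero such that $\langle DG_\phi k,D\zeta\rangle_\phi=\int k\zeta$ for all $\zeta\in\CH_\phi$. Set
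\begin{equation}\label{eq:R}
\CR_k(U,\phi)=\int k\,G_\phi k=\|DG_\phi k\|_\phi^2=\max_{\zeta\in\CH_\phi}\Big\{2\int k\zeta-\|D\zeta\|_\phi^2\Big\}.
\end{equation}
The maximizer is unique up to a constant. The functions $G_\phi k$ form a dense subspace of $\CH_\phi/\R$, because a function orthogonal to all of them is constant.

\begin{lemma}\label{lem:osc}
Let $(U,\phi)$ be smooth. Let $K\subset U$ be a convex domain containing $\supp k$, with $|\nabla\phi|\le R$ on $K$. Then $\osc_UG_\phi k\le C(K,R,k)$.
\end{lemma}
\begin{proof}
We use Stampacchia's truncation. Subtract a constant from $G_\phi k$ to obtain $u$ with $\int_Ku=0$. Lemma~\ref{lem:energy}(1) on $K$ gives
\[
\|u\|_{L^1(K)}^2\le C\|Du\|_\phi^2=C\int ku,
\]
so $\|u\|_{L^1(K)}\le C$. For $l\ge0$, let $u_l=(u-l)_+$, $M(l)=\int_Ku_l$ and $m(l)=|K\cap\{u>l\}|$. Testing with $u_l$ gives
\begin{equation}\label{eq:trunc}
\|Du_l\|_\phi^2=\int ku_l\le\|k\|_\infty M(l).
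\end{equation}
Since $M\le C$, Lemma~\ref{lem:sob} yields $\|u_l\|^2_{L^{2\kappa}(K)}\le CM(l)$. By H\"older's inequality, $M\le Cm^{2-1/\kappa}$. Now $M'=-m$ a.e.\ and $2-1/\kappa>1$, so $M$ vanishes at some $l\le C$. For this $l$, \eqref{eq:trunc} shows that $u_l$ is constant on $U$, hence zero. The same argument applies to $-u$.
\end{proof}

\subsection{Continuity of the Inverse Operator}
\begin{proposition}\label{prop:resolvent}
Let $(U_n,\phi_n)\to(U,\phi)$, and let $k\in\CC_c(U)$ with $\int k=0$. Then $G_{\phi_n}k\to G_\phi k$ in $L^1(U)$ and weakly in $L^{r_0}(U)$, and $\|DG_{\phi_n}k\|_{\phi_n}\to\|DG_\phi k\|_\phi$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to $\CR_k$.} The functions $u_n=G_{\phi_n}k$ have bounded energy by Lemma~\ref{lem:energy}(1). Along any subsequence on which they converge to some $u$, lower semicontinuity gives
\begin{equation}\label{eq:usc}
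\limsup_n\CR_k(U_n,\phi_n)\le2\int ku-\|Du\|_\phi^2\le\CR_k(U,\phi).
\end{equation}
If $\CR_k(U_n,\phi_n)\to\CR_k(U,\phi)$, then $u$ is the maximizer in \eqref{eq:R}, and the proposition follows by compactness. So it suffices to prove that $\CR_k$ is continuous.

Continuity does hold along the mollifications of any pair. Indeed, use $(G_\phi k)*\rho_\eps$ as a competitor in \eqref{eq:R}, and combine Lemma~\ref{lem:energy}(2) with \eqref{eq:usc}. This gives
\begin{equation}\label{eq:mollR}
\CR_k(U^\eps,\phi^\eps)\to\CR_k(U,\phi).
\end{equation}

\emph{Step 2: a nonlinear substitute.} Fix $s>0$ with $s\|k\|_\infty\le\frac12$. Let $\varphi$ be a convex function on $U$ whose gradient pushes $dx|_U$ forward to $\mu=(\nabla\phi)_\#((1+sk)\,dx|_U)$. Define
\[
\eta=\frac1s(\phi^*-\varphi^*)\circ\nabla\phi,\qquad\Lambda_s(U,\phi)=\int k\eta .
\]
The value of $\Lambda_s$ does not depend on the additive constant in $\varphi$. For fixed $s$, it is continuous under convergence of pairs. To see this, note that the measures $\mu_n$ converge weakly with bounded first moments. By Lemma~\ref{lem:stab}, both conjugates converge locally uniformly. Finally, $\nabla\phi_n\to\nabla\phi$ a.e.\ and boundedly on $\supp k$.

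\emph{Step 3: comparison for smooth pairs.} We claim that every smooth pair satisfies
\begin{equation}\label{eq:key}
|\Lambda_s(U,\phi)-\CR_k(U,\phi)|\le2s\,\|k\|_{L^2}^2\,\osc_UG_\phi k .
\end{equation}
The map $T=\nabla\phi$ is a diffeomorphism onto an open set $V$, with inverse $\nabla\phi^*$. On $V$, the measure $T_\#dx$ has density $p=\det D^2\phi^*$, and $\mu$ has density $(1+sk\circ T^{-1})p$. Since $\nabla\varphi^*$ pushes $\mu$ forward to $dx|_U$, the Jacobian equation \cite[Theorem~4.4]{McCann97} gives
\[
\det D^2\varphi^*=(1+sk\circ T^{-1})\,p\quad\text{a.e.\ in }V,
\]
with the Hessian taken in Alexandrov's sense.

For $0\le\lambda\le1$, put $\psi_\lambda=(1-\lambda)\phi^*+\lambda\varphi^*$. Its gradient takes values in $\overline U$, because $U$ is convex. The absolutely continuous part of its Monge--Amp\`ere measure has density $\det D^2\psi_\lambda$ \cite[Section~4]{McCann97}. Therefore, for $0\le\zeta\in\CC^1(\overline U)$,
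\[
\int_V\zeta(\nabla\psi_\lambda)\det D^2\psi_\lambda\le\int_U\zeta .
\]
Concavity of $\log\det$ gives $\det D^2\psi_\lambda\ge(1+sk\circ T^{-1})^\lambda p$. Writing $S=\nabla\varphi^*\circ T$ and changing variables, we obtain
\[
\int_U\zeta\big((1-\lambda)x+\lambda S(x)\big)\,(1+sk)^\lambda\,dx\le\int_U\zeta .
\]
Equality holds at $\lambda=0$. Differentiating there shows that the linear functional
\[
\ell(\zeta)=\int_U(x-S)\cdot\nabla\zeta-\int_U\zeta\log(1+sk)
\]
is nonnegative on nonnegative $\zeta\in\CC^1(\overline U)$. Consequently $|\ell(\zeta)|\le\ell(1)\|\zeta\|_\infty$ for all $\zeta\in\CC^1(\overline U)$. Since $\int k=0$ and $|\log(1+a)-a|\le a^2$ for $|a|\le\frac12$, we have $\ell(1)\le s^2\|k\|_{L^2}^2$.

The function $\eta$ is Lipschitz, with $\nabla\eta=s^{-1}D^2\phi\,(x-S)$ a.e. It follows that
\[
\Big|\langle D\eta,D\zeta\rangle_\phi-\int k\zeta\Big|\le2s\|k\|_{L^2}^2\|\zeta\|_\infty .
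\]
By dilation and mollification, this extends to $\zeta\in H^1(U)\cap L^\infty(U)$. Take $\zeta=G_\phi k$, which is bounded by Lemma~\ref{lem:osc} and has mean zero. Then $\langle D\eta,D\zeta\rangle_\phi=\int k\eta=\Lambda_s$ and $\int k\zeta=\CR_k$. This proves \eqref{eq:key}.

\emph{Step 4: conclusion.} Fix a convex domain $K$ with $\supp k\subset K\Subset U$. For large $n$, the gradients of $\phi_n$ and $\phi$ are bounded by one constant on a fixed neighborhood of $\overline K$. Lemma~\ref{lem:osc} therefore applies to their mollifications with one constant. Let $\eps\to0$ in \eqref{eq:key}, using \eqref{eq:mollR} and Step~2. We obtain
\[
|\Lambda_s-\CR_k|\le Cs
\]
at $(U,\phi)$ and at $(U_n,\phi_n)$ for all large $n$, with $C$ independent of $n$ and $s$. By Step~2, $\limsup_n|\CR_k(U_n,\phi_n)-\CR_k(U,\phi)|\le2Cs$. Let $s\to0$.
\end{proof}

\subsection{Linearized Monge--Amp\`ere Equation}
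Consider a pair $(U,\phi)$, a positive weight $q\in\CC(\overline U)$, a Lipschitz field $v$ satisfying \eqref{eq:V}, and $g\in L^{2d}(U)$ with $\int gq=0$. We look for $\xi\in L^1(U)$ with $\int\xi q=0$ such that $\sigma=D\xi-v(\nabla\phi)\,dx$ has finite energy and
\begin{equation}\label{eq:lin2}
\langle\sigma,D\zeta\rangle_{\phi,q}=\int g\zeta q\qquad\text{for all }\zeta\in\CH_\phi .
\end{equation}

\begin{proposition}\label{prop:lin}
This problem has a unique solution. Consider a sequence of such data with $(U_n,\phi_n)\to(U,\phi)$, $q_n\to q$, $g_n\to g$ in $L^{2d}(U)$, and $v_n\to v$ locally uniformly with a common constant in \eqref{eq:V}. Then $\|\sigma_n\|_{\phi_n}$ is bounded, and $\xi_n\to\xi$ in $L^1(U)$ and weakly in $L^{r_0}(U)$.
\end{proposition}
\begin{proof}
Put $w(x)=x\cdot v(\nabla\phi(x))$, a bounded function, and $\tau=Dw-v(\nabla\phi)\,dx$. If the pair is smooth and $v\in\CC^1$, then
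\begin{equation}\label{eq:tau}
\tau=D^2\phi\,z^0,\qquad z^0(x)=Dv(\nabla\phi(x))^\top x .
\end{equation}
By \eqref{eq:V} and the divergence theorem,
\[
\|\tau\|_\phi^2\le CL^2\int_U\frac{\Delta\phi}{1+|\nabla\phi|^2}\le CL^2\sum_{i=1}^d\int_U\partial_i\arctan(\partial_i\phi)\le CL^2\,\mathrm{Per}(U),
\]
where $C$ depends only on $d$ and $\sup_U|x|$. Mollifying $\phi$ and $v$, and using Lemma~\ref{lem:energy}(3), extends the bound on $\|\tau\|_\phi$ to general data.

Thus $\sigma$ has finite energy exactly when $\theta=\xi-w$ belongs to $\CH_\phi$, and \eqref{eq:lin2} becomes
\begin{equation}\label{eq:theta}
\langle D\theta,D\zeta\rangle_{\phi,q}=\int g\zeta q-\langle\tau,D\zeta\rangle_{\phi,q}.
\end{equation}
By Lemma~\ref{lem:energy}(1), the right side is a bounded functional on $\CH_\phi/\R$. The Riesz theorem gives existence and uniqueness. It also gives bounds on $\|D\theta_n\|_{\phi_n}$ and $\|\sigma_n\|_{\phi_n}$ that are uniform along the sequence.

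By compactness, every subsequence of $\xi_n$ has a further subsequence converging, in the stated senses, to some $\xi'$ with $\int\xi'q=0$. Along it, $\sigma_n\to\sigma'=D\xi'-v(\nabla\phi)\,dx$ in distributions, and $\sigma'$ has finite energy. Test the $n$th equation with $G_{\phi_n}k$. Proposition~\ref{prop:resolvent} and Lemma~\ref{lem:energy}(4) allow us to pass to the limit:
\[
\langle\sigma',DG_\phi k\rangle_{\phi,q}=\int g\,(G_\phi k)\,q .
\]
The functions $G_\phi k$ are dense, so $\xi'$ solves \eqref{eq:lin2}. Hence $\xi'=\xi$.
\end{proof}

\begin{corollary}\label{cor:cont}
Let $U_n$ exhaust $\Omega$, let $q_n\to q$ be probability densities on $U_n$, and let $P_n\to P$ weakly. Let $v_n\to v$ and $f_n\to f$ locally uniformly, where $f_n$ is continuous and $\int f_n\,dP_n=0$. Assume that \eqref{eq:V} and \eqref{eq:F} hold with common constants. Then the normalized potentials $\phi_n$ converge in $L^1$. The solutions of \eqref{eq:lin2} with $g_n=f_n(\nabla\phi_n)$ converge, as in Proposition~\ref{prop:lin}, to the solution with $g=f(\nabla\phi_P)$.
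\end{corollary}
\begin{proof}
Lemma~\ref{lem:stab} gives convergence of the pairs and of the potentials. The $g_n$ converge a.e.\ and are bounded in $L^\beta$ with $\beta>2d$, so they converge in $L^{2d}$.
\end{proof}

For bounded targets, a Moser-type iteration controls all moments.

\begin{lemma}\label{lem:Lr}
In \eqref{eq:lin2}, suppose that the pair is smooth, that $v\in\CC^1$ and $\xi\in\CC^1(\overline U)$, and that $|\nabla\phi|+|g|\le R$. Then $\|\xi\|_{L^r}\le C_r$ for every $r<\infty$. The constant depends only on $r,d,R,L$, the bounds on $q$, $\sup_U|x|$, and the inradius of $U$.
\end{lemma}
\begin{proof}
It suffices to bound $\theta=\xi-w$. The preceding energy estimate gives $\|\theta\|_{L^1}\le C$. Put $a_j=\int\theta^{2j}(1+\Delta\phi)$; the divergence theorem gives $a_0\le C$. For $j\ge1$, test \eqref{eq:theta} with $\theta^{2j-1}$. Since $z^0$ in \eqref{eq:tau} is bounded, Young's inequality yields
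\[
\|D(\theta^j)\|_\phi^2\le C_j\Big(\int\theta^{2j-2}\Delta\phi+\int|\theta|^{2j-1}\Big)\le C_j\big(a_{j-1}+\sqrt{a_{j-1}a_j}\big).
\]
Lemma~\ref{lem:sob}, applied to $\theta^j$, then gives $a_j\le C_j(a_{j-1}+\|\theta^j\|_{L^1}^2)$. This bounds $a_1$. Since $\|\theta^j\|_{L^1}^2\le a_1a_{j-1}$, it bounds every $a_j$ by induction.
\end{proof}

\subsection{Passage to the Limit}
Define $\xi_t$ as the solution of \eqref{eq:lin} provided by Proposition~\ref{prop:lin}. By Corollary~\ref{cor:cont}, $t\mapsto\xi_t$ is continuous in $L^1$ and weakly continuous in $L^{r_0}$, and $\|\sigma_t\|_{\phi_t}$ is locally bounded. Fix a compact interval $J\subset I$ containing $0$. We prove that
\begin{equation}\label{eq:FTC}
\phi_t-\phi_0=\int_0^t\xi_s\,ds\quad\text{in }L^1(\Omega),\qquad t\in J .
\end{equation}

\emph{Bounded support.} The supports of $P_t$, $t\in J$, lie in a fixed ball. Cutting $v$ off outside that ball changes neither $P_t$ nor \eqref{eq:lin}. We may thus assume that $v_t$ and $P_t$ are supported in a fixed compact subset of an open ball $B$. Choose:
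\begin{itemize}
\item smooth uniformly convex domains $U_n$ exhausting $\Omega$, and smooth positive probability densities $q_n\to q$ on $\overline{U_n}$;
\item fields $v^n$, smooth in $(t,y)$ and supported in $B$, converging uniformly to $v$ for $t\in J$ with a common constant in \eqref{eq:V};
\item functions $\tilde f^n$, smooth in $(t,y)$, converging locally uniformly to $f$ on $J\times\R^d$;
\item probability measures $P_0^n\to P_0$ with smooth positive densities on $\overline B$.
\end{itemize}
Define $P^n_t$ by condition (2) of Definition~\ref{def:adm} with these data, and normalize it to mass one. Its density is positive on $\overline B$ and smooth in $(t,y)$. It solves \eqref{eq:continuity} with $v^n$ and $f^n_t=\tilde f^n_t-\int\tilde f^n_t\,dP^n_t$.

Let $\phi^n_t$ be the normalized potential from $q_n\,dx$ to $P_t^n$. By \cite{Caf96,Urbas}, $(U_n,\phi_t^n)$ is a smooth pair and $T=\nabla\phi^n_t$ is a diffeomorphism of $\overline{U_n}$ onto $\overline B$. By \cite[Corollary~3.5]{GS} (see also \cite{Loeper} and \cite[Theorem~1.5]{CDK}), the curve $t\mapsto\phi^n_t$ is $\CC^1$ in $\CC^2(\overline{U_n})$. Call its derivative $\xi^n_t$. For $b\in\CC^1(\overline B)$, differentiating the identity $\int b(\nabla\phi^n_t)q_n=\int b\,dP^n_t$ gives
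\[
\int\nabla b(T)\cdot\big(\nabla\xi^n_t-v^n_t(T)\big)\,q_n=\int f^n_t(T)\,b(T)\,q_n .
\]
With $\zeta=b\circ T$ we have $\nabla b(T)=[D^2\phi_t^n]^{-1}\nabla\zeta$. So this is \eqref{eq:lin2} for $\zeta\in\CC^1(\overline{U_n})$, and by density for $\zeta\in H^1(U_n)$.

Whenever $t_n\to t$ in $J$, we have $P^n_{t_n}\to P_t$ weakly and $f^n_{t_n}\to f_t$ locally uniformly. Corollary~\ref{cor:cont} gives $\phi^n_{t_n}\to\phi_t$ and $\xi^n_{t_n}\to\xi_t$ in $L^1$. Hence $\xi^n_t\to\xi_t$ uniformly on $J$, and \eqref{eq:FTC} follows from the same identity for $\phi^n_t$. Lemma~\ref{lem:Lr} and Fatou's lemma give $\sup_{t\in J}\|\xi_t\|_{L^r}<\infty$ for every $r<\infty$. By interpolation, $\xi_t$ is continuous in every such $L^r$.

\emph{General case.} Set
\[
N_n(t)=\int_{\{|y|\le n\}}e^{F_t}\,dP_0,\qquad P^n_t=N_n(t)^{-1}(X_t)_\#\big(\mathbf 1_{\{|y|\le n\}}e^{F_t}P_0\big).
\]
By Dini's theorem, $N_n\to1$ uniformly on $J$. For large $n$, this curve is admissible with $v$ and $f^n_t=f_t-\int f_t\,dP^n_t$, and it has bounded support. Moreover, for $t\in J$, we have $P^n_t\le2P_t$, and $P^n_t-P_t\to0$ in total variation uniformly in $t$. By \eqref{eq:F}, $\int f_t\,dP_t^n\to0$ uniformly on $J$. Corollary~\ref{cor:cont} applies along every sequence $t_n\to t$ as before, and \eqref{eq:FTC} passes to the limit.

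This proves (i) and (ii). By \eqref{eq:CS}, the measures $D\xi_t$ have locally bounded mass, uniformly on $J$, and so they are vaguely continuous in $t$. Taking gradients in \eqref{eq:FTC} proves (iii). \qed

\section{Proof of Theorem~\ref{thm:maps}}\label{sec:maps}
Write $T_t=\nabla\phi_t$, and let $A_t$ be the density of the absolutely continuous part of $D^2\phi_t$. Parts (a) and (b) rest on the following lemma. Its first step is a variant of the second-order stability theorem of De Philippis and Figalli \cite{DPF}.

\begin{lemma}\label{lem:strong}
Assume that $P_0$ is absolutely continuous and that $\|\sigma_t\|_{\phi_t,q}\to\|\sigma_{t_0}\|_{\phi_{t_0},q}$ as $t\to t_0$. Then $|D\xi_t-D\xi_{t_0}|(E)\to0$ for every compact $E\subset\Omega$ on which $D^2\phi_{t_0}$ is absolutely continuous.
\end{lemma}
\begin{proof}
The maps $X_t\circ X_{t_0}^{-1}$ tend to the identity, with bi-Lipschitz constants tending to one. Hence the densities satisfy $p_t\to p_{t_0}$ in $L^1$. Since $T_t\to T_{t_0}$ a.e.\ and $(T_t)_\#Q=P_t$, Lusin's theorem gives $p_t(T_t)\to p_{t_0}(T_{t_0})$ in measure. The Jacobian equation $p_t(T_t)\det A_t=q$ then shows that $\det A_t\to\det A_{t_0}>0$ in measure.

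Take any sequence $t\to t_0$, and pass to a subsequence along which this convergence holds a.e. By the theorems of Lusin and Egorov, $\Omega$ is covered up to a null set by countably many compact sets $E'$ with three properties: the convergence is uniform on $E'$, the measure $D^2\phi_{t_0}$ is absolutely continuous on $E'$, and $A_{t_0}$ is continuous and positive definite on $E'$. Vague convergence of the Hessians gives $\limsup\int_{E'}\tr(A_{t_0}^{-1}A_t)\le d|E'|$. Therefore
\[
\int_{E'}\big[\tr(A_{t_0}^{-1}A_t)-d-\log\det(A_{t_0}^{-1}A_t)\big]\to0 .
\]
The integrand is nonnegative and is small only when $A_t$ is close to $A_{t_0}$. Thus $A_t\to A_{t_0}$ in measure. Since $\limsup\Delta\phi_t(E)\le\int_E\tr A_{t_0}$, Scheff\'e's lemma yields
\begin{equation}\label{eq:TV}
|D^2\phi_t-D^2\phi_{t_0}|(E)\to0 .
\end{equation}

Given $\eps>0$, choose $b\in\CC_c(\Omega;\R^d)$ with $\|\sigma_{t_0}-D^2\phi_{t_0}b\|_{\phi_{t_0},q}<\eps$. Expanding the square, and using vague convergence and the hypothesis, gives $\|\sigma_t-D^2\phi_tb\|_{\phi_t,q}<\eps$ for $t$ near $t_0$. By \eqref{eq:CS} and \eqref{eq:TV}, $\limsup|\sigma_t-\sigma_{t_0}|(E)\le C_E\,\eps$. Finally, $v_t(T_t)\to v_{t_0}(T_{t_0})$ in $L^1$.
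\end{proof}

\begin{proof}[Proof of (a)]
Here $\xi_t\in\CH_{\phi_t}$, so $\|\sigma_t\|^2_{\phi_t,q}=\int f_t(T_t)\xi_t\,dQ$. This is continuous in $t$, because $f_t(T_t)$ is continuous in $L^{2d}$ and $\xi_t$ is weakly continuous in $L^{r_0}$. For $E$ as in Lemma~\ref{lem:strong}, Theorem~\ref{thm:main}(iii) gives
\[
\Big\|\frac{T_t-T_{t_0}}{t-t_0}-\nabla\xi_{t_0}\Big\|_{L^1(E)}\le\sup_{|s-t_0|\le|t-t_0|}|D\xi_s-D\xi_{t_0}|(E)\to0 .
\]
Such sets $E$ can be chosen with $|\Omega\setminus E|$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of (b)]
For $t$ near $t_0$, the density of $P_t$ is uniformly bounded away from $0$ and $\infty$ on the convex domain $X_t(\Omega_0)$, whose inner and outer radii are controlled. By \cite{Caf92}, $\phi_t$ is an Alexandrov solution. The theorem of Savin and Yu \cite[Theorem~1.1]{SY} gives $\|D^2\phi_t\|_{L^{1+\eps}(\Omega)}\le C$, where $\eps>0$ and $C$ depend only on $d$, the density bounds, and the radii of the two convex domains.

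By H\"older's inequality, $\sigma_t$ is then a function bounded in $L^{s_0}(\Omega)$, where $s_0=(2+2\eps)/(2+\eps)>1$. In particular, it is weakly continuous in that space. The Sobolev chain rule shows that \eqref{eq:tau} remains valid. Testing \eqref{eq:lin} with $\theta_t=\xi_t-x\cdot v_t(T_t)$ gives
\[
\|\sigma_t\|_{\phi_t,q}^2=\int f_t(T_t)\,\theta_t\,dQ+\int\big(Dv_t(T_t)^\top x\big)\cdot\sigma_t\,dQ .
\]
Both terms are continuous in $t$. By Lemma~\ref{lem:strong}, $\nabla\xi_t$ is continuous in $L^1_{\rm loc}$, and hence in $L^s(\Omega)$ for $s<s_0$. Take gradients in \eqref{eq:FTC}.
\end{proof}

\begin{proof}[Proof of (c)]
We localize as in the partial regularity theory of Figalli and Kim \cite{FK}. For a.e.\ $x_0$, the function $\phi_{t_0}$ is differentiable at $x_0$, its gradient there lies in $V$, and its supporting affine function $l$ touches it only at $x_0$. The last property holds because $A_{t_0}>0$ a.e. If $V$ is a convex domain and $\log p_{t_0}$ is bounded, every $x_0$ has these properties by \cite{Caf92}.

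Choose a closed ball $B\subset V$ centered at $T_{t_0}(x_0)$. Choose $h>0$ so small that $S=\{\phi_{t_0}<l+2h\}\Subset\Omega$ and $\partial\phi_{t_0}(\overline S)\subset\operatorname{int}B$. For $t$ near $t_0$ we still have $\partial\phi_t(\overline S)\subset B$. The section $\{\phi_t<l+h\}$ is compactly contained in $S$ and contains a fixed ball around $x_0$.

Because $p_t>0$ on $B$, the function $\phi_t$ solves $\det D^2\phi_t=q/p_t(\nabla\phi_t)$ in $S$ in Alexandrov's sense. Caffarelli's interior estimates \cite[Chapter~4]{Figalli} give first a $\CC^{1,\alpha'}$ bound for some $\alpha'>0$, and then a $\CC^{2,\alpha}$ bound, on a fixed ball around $x_0$. These bounds are uniform in $t$, and so is the positivity of $D^2\phi_t$ on that ball.

For $s\ne t$ near $t_0$, put $u_{s,t}=(\phi_s-\phi_t)/(s-t)$ and $\phi_{s,t}^\lambda=(1-\lambda)\phi_t+\lambda\phi_s$. Subtracting the logarithms of the two equations gives
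\[
\tr(a_{s,t}D^2u_{s,t})+b_{s,t}\cdot\nabla u_{s,t}=-\frac{\log p_s-\log p_t}{s-t}(T_t),
\]
where
\[
a_{s,t}=\int_0^1[D^2\phi^\lambda_{s,t}]^{-1}d\lambda,\qquad b_{s,t}=\int_0^1\nabla\log p_s(\nabla\phi^\lambda_{s,t})\,d\lambda .
\]
The coefficients and the right side are bounded in $\CC^{0,\alpha}$, and $u_{s,t}$ is bounded in $L^1$ by Theorem~\ref{thm:main}. The interior Schauder estimate, with the $L^1$ norm as lower-order term, bounds $u_{s,t}$ in $\CC^{2,\alpha}$ on a smaller ball. In particular, $t\mapsto\phi_t$ is continuous in $\CC^{2,\alpha}$ there.

As $s,t\to t_1$, the coefficients and the right side therefore converge in $\CC^{0,\alpha}$. For $b_{s,t}$ this uses $\gamma>\alpha$. Also $u_{s,t}\to\xi_{t_1}$ in $L^1$, by Theorem~\ref{thm:main}. Applying the Schauder estimate to differences of these quotients shows that they converge in $\CC^{2,\alpha}(B_0)$, for a still smaller ball $B_0$. Hence $t\mapsto\phi_t$ is $\CC^1$ in $\CC^{2,\alpha}(B_0)$, and the limit equation is the first line of \eqref{eq:classical}.
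\end{proof}

\end{document}
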